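# The parabolic Calderón problem with time-dependent coefficients and data on one boundary patch

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet-to-Neumann map on an arbitrary open boundary patch determines a smooth second-order parabolic operator with time-dependent coefficients, and the underlying manifold, up to the natural gauge. The result holds in every dimension, without geometric assumptions and without initial or final measurements. When only the potential is unknown, it may be merely bounded.

## 1. Results

Let $M$ be a compact connected smooth manifold of dimension $n\ge1$ with boundary. Put $I=(0,T)$ and
$$P=\partial_t-\Delta_{g(t)}+X+q .$$
All coefficients are real and depend on $(t,x)$. The metric $g$ and the spatial vector field $X$ are smooth on $[0,T]\times M$, and $q$ is bounded.

Let $\Gamma\subset\partial M$ be open and nonempty, and let $\beta>0$ be smooth on $I\times\Gamma$. For $f\in C_c^\infty(I\times\Gamma)$, solve $Pu=0$ with $u(0)=0$ and $u|_{I\times\partial M}=f$. Set
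$$\Lambda f=\beta\,\partial_\nu u|_{I\times\Gamma},$$
where $\nu$ is the outward unit normal for $g(t)$. The factor $\beta$ allows for different normalizations of the flux and need not be known.

**Theorem 1.** Let $P_1,P_2$ have smooth coefficients on $n$-manifolds $M_1,M_2$ whose boundaries share $\Gamma$. Suppose $\Lambda_1=\Lambda_2$. Then $\beta_1=\beta_2$, and there are a diffeomorphism $\Psi(t,x)=(t,\Psi_t(x))$ of $I\times M_1$ onto $I\times M_2$ and a smooth function $c>0$ such that
$$P_1(c\,u\circ\Psi)=c\,(P_2u)\circ\Psi\qquad\text{for all }u .$$
On $I\times\Gamma$ we have $\Psi=\mathrm{id}$, $c=1$ and $\partial_\nu c=0$. In particular, every $\Psi_t$ is an isometry.

Conversely, these conditions imply $\Lambda_1=\Lambda_2$.

**Theorem 2.** Fix $M,g,X,\beta$, and let $q_1,q_2\in L^\infty(I\times M)$. If $\Lambda_1=\Lambda_2$, then $q_1=q_2$.

**Corollary 3.** Consider $\mathsf m\,\partial_tu=\nabla\cdot(\mathsf k\nabla u)$ on a smooth bounded domain in $\mathbb R^n$, $n\ge2$, with smooth positive $\mathsf m(t,x)$ and $\mathsf k(t,x)$. The map from temperature to heat flux on any open boundary patch determines $\mathsf m$ and $\mathsf k$.

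### Previous results

For time-independent coefficients the problem reduces to inverse spectral theory [CaK, KKLM]. That reduction is unavailable here.

*Leading coefficients.* Feizmohammadi [Fe] proved the conclusion of Corollary 3 from data on the whole boundary, assuming that each metric $(\mathsf m/\mathsf k)\,dx^2$ is simple. He also treated anisotropic media in dimension two under a simplicity assumption, and left higher dimensions open. Theorem 1 removes the restrictions on isotropy, dimension, geometry and the measurement set.

*Lower-order coefficients.* In Euclidean domains, Choulli and Kian [ChK] use inputs and outputs on roughly half of the boundary each. Buisson [Bu] measures on the part illuminated from an exterior point, with inputs on the whole boundary. Zheng, Duan and Jing [ZDJ] treat conformally transversally anisotropic manifolds under a ray transform hypothesis, using initial and final states as additional data. Feizmohammadi, Kian and Uhlmann posed the Euclidean case of Theorem 2 as problem (IP2) in [FKU]. They solved its linearization at $q=0$ for perturbations vanishing near $t=0$ and $t=T$. Theorem 2 solves (IP2).

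*Elliptic equations.* A solution of the smooth anisotropic Calderón problem was announced by OpenAI in 2026; see the accounts in [BLU, W]. Chen, Jiang, Liu and Tao [CJLT] treat smooth potentials on a given manifold. These results concern stationary equations, and none is used below.

### Method and credit

Our weight resembles that of [ZDJ]. There the time slope of a Carleman weight is detuned from its eikonal value. The conjugated heat operator becomes a semiclassical Helmholtz operator whose frequency is set by the detuning, and the estimates are made uniform in the parameters. We work in doubled variables, with a detuning $F$ that depends on position:
$$e^{\Phi}=(t-s)^{-\tau}\exp\frac{|x-y|^2/8-F}{t-s}.$$
For $F=0$ this is a classical Gaussian Carleman weight; see [Es].

Several structural ideas come from the elliptic works above. These are a kernel solving one equation in each variable, transfer formulas on shrinking sets, and recovery of the metric from spanning Hessians. The use of solutions as coordinates comes from [LLS].

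Two ingredients are new. We construct the kernel globally by null controllability (§4). We then control its essential singularity by a Carleman estimate that stays uniform as $F$ becomes small (§3).

## 2. Standard tools

Write $z=(t,x)$, $z'=(s,y)$ and $\sigma=t-s$. In coordinates, put $w=x-y$. Charts keep time as a coordinate, up to translation. The symbol $\nabla$ denotes the spatial gradient and $d$ the space-time differential.

Let $U(t,s)$ be the Dirichlet evolution of $P$, with kernel $G(z,z')$. Kernels are densities in $y$, and the transpose $P^*$ acts on densities. Let $u^f$ solve $Pu^f=f$ with zero initial and boundary values. In §§2–5 the boundary may be empty.

We use standard parabolic regularity and maximum principles. In particular, solutions are locally in $W^{2,1}_p$ for every $p<\infty$. We also use three further facts.

**(UC) Unique continuation** [SS]. Suppose a solution of $Pu=0$ or $P^*u=0$ in an open set vanishes near a point $z$. Then it vanishes near the whole connected component of $z$ in its time slice.

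**(G) Gaussian bound.** Take an interior chart in which the principal matrix at $0$ is the identity. For $z,z'$ near $0$ and $\sigma>0$,
$$|G|+\sqrt\sigma\,(|\nabla_xG|+|\nabla_yG|)\le C\sigma^{-n/2}e^{-|w|^2/(6\sigma)} .$$
This follows by Davies' method [Da]. Let $\varphi$ be the distance from $y$ for the metric frozen at the central time. For nearby times, the energy inequality gives $\|e^{k\varphi}U(t,s)e^{-k\varphi}\|\le Ce^{1.1k^2\sigma}$. Optimize in $k$, and apply interior estimates in both variables on cylinders whose radius is a small multiple of $\sqrt\sigma$.

**(NC) Null controllability** [FI]. Let $W_0\subset M^\circ$ be open and nonempty. For $0<s<t<T$ and $\varphi\in L^2(M)$, there is $f\in L^2((s,t)\times W_0)$ with
$$u^f(t)=U(t,s)\varphi,\qquad \|f\|\le e^{C/\sigma}\|\varphi\| .$$

We recall the proof, to show that it covers time-dependent metrics on manifolds. By duality and time reversal, it suffices to prove $\|u(\sigma)\|\le e^{C/\sigma}\|u\|_{L^2((0,\sigma)\times W_0)}$ for Dirichlet solutions of an equation of the same form.

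Choose $\eta$ with all critical points in some $W_1\Subset W_0$, and with $\eta=0$ and $\partial_\nu\eta<0$ on $\partial M$. Put
$$\theta=\frac\mu t+\frac\mu{\sigma-t},\qquad \phi=\theta\,(e^{\lambda\eta}-2\max e^{\lambda\eta}),\qquad v=e^\phi u .$$
Then $e^\phi(\partial_t-\Delta)u=Sv+Av-(\Delta\phi)v$, where $S=-\Delta-|\nabla\phi|^2-\phi_t$ and $A=\partial_t+2\nabla\phi\cdot\nabla+2\Delta\phi$. Integration by parts gives
$$\langle Sv,Av\rangle\ge\int 2\nabla^2\phi(\nabla v,\nabla v)+\Delta\phi\,|\nabla v|^2+\big(2\nabla^2\phi(\nabla\phi,\nabla\phi)-|\nabla\phi|^2\Delta\phi\big)v^2-C_\lambda\int\Big(|\nabla v|^2+\frac{\theta^3}\mu v^2\Big).$$
The omitted boundary term is nonnegative, and $\partial_tg$ contributes only to the last integral. Taking $\lambda$ and then $\mu$ large, we bound $\int(\theta|\nabla v|^2+\theta^3v^2)$ by a constant times the same integral over $W_1$. The Caccioppoli and energy inequalities finish the proof.

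## 3. A Carleman estimate in doubled variables

### 3.1 Statement

Let $B_r$ be the ball of radius $r$ about $0\in\mathbb R^{1+n}$. Let $a_1,a_2$ be smooth real symmetric matrices near $0$ with $a_j(0)=\mathrm{Id}$. Put
$$\mathcal A=\partial_t-a_2(z)(\nabla_x,\nabla_x)+\cdots,\qquad \mathcal B=-\partial_s-a_1(z')(\nabla_y,\nabla_y)+\cdots ,$$
where the dots are spatial terms of order at most one with bounded coefficients.

Let $\psi_0$ be smooth, with $\psi_0(0)=0$ and $\nabla\psi_0(0)=e_n$. Set
$$\psi=\psi_0-N\psi_0^2+|z|^2,\qquad m=\psi(z)+\psi(z').$$
If $r$ is small depending on $N$, then on $B_{2r}$
$$\psi''(V,\bar V)\le C_0|V|^2-N|d\psi\cdot V|^2\qquad(V\in\mathbb C^{1+n}),\tag{1}$$
with $C_0$ independent of $N$.

Put $m_*=r^2+2\sup_{B_r}|\psi|$. For $0<\varepsilon\le1$, $0<\delta\le r^{10}$ and $|m_0|\le m_*$, define the increasing function $F=F(m)>0$ by
$$m-m_0=\varepsilon\sqrt F-(\delta/F)^{1/8}.\tag{2}$$
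On $\mathcal D=\{(z,z')\in B_r\times B_r:\sigma>0\}$, let
$$\Theta=|w|^2/8-F,\qquad \Phi=\Theta/\sigma-\tau\log\sigma .$$
We use the closeness hypothesis
$$\mathrm H(m_0,\delta):\qquad |a_1-a_2|\le\delta^{2/3}\quad\text{on }B_{2r}\cap\{2\psi<m_0\}.$$

**Proposition 4.** There is $N$ with the following property. For all small $r$ and all $\varepsilon\in(0,1]$, there are $C,\tau_0\ge1$ such that
$$\int\sigma^{-1}e^{2\Phi}|v|^2\le C\int e^{2\Phi}\big(|\mathcal Av|^2+|\mathcal Bv|^2\big),\qquad v\in C_c^\infty(\mathcal D),\tag{3}$$
for every $\tau\ge\tau_0$ and all $m_0,\delta$ satisfying $\mathrm H(m_0,\delta)$.

### 3.2 Scales

In §§3.2–3.3, constants may depend on $N$, but not on $r,\varepsilon,m_0,\delta$ or $\tau\ge1$.

Put $\alpha_1=\varepsilon\sqrt F$, $\alpha_2=(\delta/F)^{1/8}$ and
$$\rho=\frac{dm}{d\log F}=\frac{\alpha_1}2+\frac{\alpha_2}8 .$$
On $B_{2r}\times B_{2r}$ we have $|\alpha_1-\alpha_2|\le Cr$ and $\alpha_1\alpha_2^4\le r^5$. Hence $\alpha_1+\alpha_2\le Cr\le1$. Differentiation now gives
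$$F\ge\delta,\quad \rho\le Cr,\quad \sqrt F\le\frac{2\rho}\varepsilon,\quad -\frac18\le\frac{d\rho}{dm}\le\frac12,\quad \Big|\frac{d^k\log F}{dm^k}\Big|\le \frac{C_k}{\rho^{k}}\quad(k\ge1).\tag{4}$$
At a point of $\mathcal D$, define
$$R^2=F+|w|^2+\tau\sigma,\qquad \kappa=\frac R{\rho+R},\qquad L^2=F+\frac{F^2}{\rho^2}.$$

**Lemma 5.** There is $c_0>0$ such that, under $\mathrm H(m_0,\delta)$, every point of $\mathcal D$ satisfies
$$|z-z'|\le Cr\kappa,\qquad \rho^{|\alpha|}\sup_{B(z,c_0\rho)}|\partial^\alpha(a_1-a_2)|\le C_\alpha r\kappa .$$

*Proof.* The first bound follows from $|z-z'|\le2\min(R,r)$ and $\rho\le Cr$. If $R>c_0\rho$, then $\kappa\ge1/C$, and the second bound follows from $a_1(0)=a_2(0)$.

Suppose $R\le c_0\rho$. Then $\alpha_1\le\rho$, so $m_0-m=8\rho-5\alpha_1\ge3\rho$. For small $c_0$, the ball $B(z,2c_0\rho)$ therefore lies in $B_{2r}\cap\{2\psi<m_0\}$. Rescale this ball to unit size. Interpolating between the bound $\delta^{2/3}$ and fixed bounds on higher derivatives gives
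$$\rho^{|\alpha|}|\partial^\alpha(a_1-a_2)|\le C_\alpha\delta^{1/2}\le C_\alpha R\le C_\alpha r\kappa .\qquad\square$$

### 3.3 A positive Poisson bracket

Fix a point of $\mathcal D$ and a real covector $\Xi$. Let $\zeta_1,\zeta_2$ be the $x$- and $y$-components of $i\Xi-d\Phi$. Define
$$V_1=\sigma\,(1,-2a_2(z)\zeta_1),\qquad V_2=\sigma\,(1,2a_1(z')\zeta_2),$$
$$v_1=d\psi(z)\cdot V_1,\quad v_2=d\psi(z')\cdot V_2,\qquad \lambda_1=1+v_2/\rho,\quad \lambda_2=1-v_1/\rho .$$
Freeze the complex numbers $\lambda_1,\lambda_2$. Let $p$ be the symbol obtained from the displayed terms of $\lambda_1\mathcal A-\lambda_2\mathcal B$ by replacing $\partial$ with $i\Xi-d\Phi$.

**Lemma 6.** For every $C_1$ there is $N$ such that the following holds for small $r$. If $\mathrm H(m_0,\delta)$ holds and $R+|V_1|+|V_2|\le C_1L$, then at the chosen point and covector
$$\frac1{2i}\{\bar p,p\}\ge\frac{L^4}{400\,\sigma^3\rho^2}.$$

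*Proof.* Put $\mu=L^2/\rho$, $S=v_1+v_2$ and $D=v_2-v_1$. The assumptions give
$$|\lambda_j|\le C(1+L/\rho),\qquad \sigma\le C\sqrt r\,L,\qquad (1+L/\rho)(\kappa L+F/\rho)\le C\mu .\tag{5}$$
For the last inequality, use $\kappa\le\min(1,C_1L/\rho)$, $F\le L^2$ and $F/\rho\le L$.

*The bracket.* We have $\partial_\Xi p=iZ$, where $Z=(\lambda_1V_1,\lambda_2V_2)/\sigma$. Hence
$$\frac1{2i}\{\bar p,p\}=\Phi''(Z,\bar Z)+\sigma^{-3}\big(|\lambda_1|^2\Pi_2(z,V_1)-|\lambda_2|^2\Pi_1(z',V_2)\big).$$
Here $\Pi_j(z,V)=\frac14\operatorname{Re}[(\partial_{\bar V}a_j)(a_j^{-1}V',a_j^{-1}V')]$, and $V'$ is the spatial part of $V$.

The choice of $\lambda_j$ gives $Z\sigma=S/\rho$ and $Zm=S/\sigma$. Thus $Z(F/\sigma)=0$. Put
$$E=\lambda_1V_1-\lambda_2V_2-(\lambda_1-\lambda_2)(z-z').$$
This vector has zero time component. The Hessian of $|w|^2/(8\sigma)$ on $(Z,\bar Z)$ equals $|E|^2/(4\sigma^3)$. The function $-\tau\log\sigma$ is convex, and $(\log F)''\le1/(8\rho^2)$ by (4). Therefore
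$$\frac{\sigma^3}{2i}\{\bar p,p\}\ge\frac14|E|^2-\frac98\,\frac{F|S|^2}{\rho^2}+\mathcal E,\tag{6}$$
where
$$\mathcal E=-\frac F\rho\sum_j|\lambda_j|^2\psi''(V_j,\bar V_j)+|\lambda_1|^2\Pi_2(z,V_1)-|\lambda_2|^2\Pi_1(z',V_2).$$
The two Hessians of $\psi$ are evaluated at $z$ and $z'$ respectively.

*The main terms.* We have
$$\operatorname{Re}V_1'=a_2(z)\Big(\frac w2-\frac{2F}\rho\nabla\psi(z)\Big),\qquad \operatorname{Re}V_2'=a_1(z')\Big(\frac w2+\frac{2F}\rho\nabla\psi(z')\Big).\tag{7}$$
Together with Lemma 5, this gives
$$\operatorname{Re}S=d\psi(z)\cdot(z-z')+O(\sqrt r\,L),\qquad \operatorname{Re}D=4F/\rho+O(r)(\kappa L+F/\rho).$$
Also $\lambda_1v_1-\lambda_2v_2=-D+(S^2-D^2)/(2\rho)$ and $S^2-2S\operatorname{Re}S=-|S|^2$. Write $D''=\operatorname{Im}D$ and $D_0=4F/\rho+iD''$. Using (5), we obtain
$$d\psi(z)\cdot E=-E_0+O(\sqrt r\,\mu),\qquad E_0=D_0+\frac{D_0^2+|S|^2}{2\rho}.\tag{8}$$
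The real and imaginary parts of $\rho E_0$ are
$$e_1=4F+\frac{8F^2}{\rho^2}+\frac{|S|^2-D''^2}2,\qquad e_2=D''\Big(\rho+\frac{4F}\rho\Big).$$
Thus $|S|^2\le2e_1-8F+D''^2$ and $e_2^2\ge16FD''^2$. It follows that
$$\tfrac15\rho^2|E_0|^2-F|S|^2\ge\tfrac15(e_1-5F)^2+3F^2 .\tag{9}$$
In particular, $\rho|E_0|\ge\sqrt{15}\,F$. If $|D''|\le2F/\rho$, then $e_1\ge6F^2/\rho^2$. Otherwise $|e_2|\ge8F^2/\rho^2$. Hence $|E_0|\ge\mu$.

Since $|\nabla\psi|=1+O(r)$, (8) gives $|E|\ge(1-C\sqrt r)|E_0|\ge\mu/2$. We have $\frac14-\frac9{40}=\frac1{40}$. By (9), the first two terms of (6) therefore sum to at least $|E|^2/50$ for small $r$.

*The error.* It remains to prove $\mathcal E\ge-C\sqrt r\,|E|^2$. There are three cases.

1. Suppose $L\le\rho$. Then $|\lambda_j-1|\le CL/\rho$ and $|V_1-V_2|\le|E|+C\mu$. By Lemma 5, the coefficients of the cubic forms $\Pi_2(z,\cdot)$ and $\Pi_1(z',\cdot)$ differ by $O(r\kappa/\rho)$. Thus
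$$|\mathcal E|\le C\big(L^4/\rho+L^2|V_1-V_2|+r\kappa L^3/\rho\big)\le Cr|E|^2 .$$

2. Suppose $\rho\le L\le\sqrt r$. Then $|\mathcal E|\le C(L/\rho)^2L^3\le C\sqrt r\,\mu^2$.

3. Suppose $L\ge\sqrt r$. Then $F\le\rho L\le C\sqrt r\,L^2$, so $F/\rho=(1+O(\sqrt r))L$. Since $|z-z'|\le2r$, (7) gives $|v_j|\ge L$. By (1),
$$\mathcal E\ge(N/2-C_2)L^3\sum_j|\lambda_j|^2,$$
with $C_2$ independent of $N$. Take $N=2C_2$. $\square$

### 3.4 Proof of Proposition 4

Step 4 below uses Lemma 6 with an absolute constant $C_1$. Fix the corresponding $N$ and a small $r$. Constants may now depend on $r$ and $\varepsilon$.

**Step 1. Rescaling.** Fix a center in $\mathcal D$, with values $\sigma_0,w_0,R,\rho,\kappa$. Put $h=\sigma_0/R^2\le1/\tau$. Introduce coordinates $Y=(\mathsf s,\mathsf t,\mathsf w,\mathsf x)$, vanishing at the center, by
$$\sigma=\sigma_0(1+\mathsf s),\quad \frac{t+s}2=\bar t_0+\frac{\sigma_0}\kappa\mathsf t,\quad w=w_0+R\mathsf w,\quad \frac{x+y}2=\bar x_0+\frac R\kappa\mathsf x .$$
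Call $\{|Y|<b\}$ a box of size $b$.

For small $b$, the quantities $z$, $z'$ and $\rho$ change by $O(b(\rho+R))$ on the part of the box in $\mathcal D$. The function $\sqrt F$ changes by $O(bR)$. Indeed, $\log F$ changes by $O(b)$ when $R\le\rho$, and otherwise we use $|d\sqrt F/dm|\le1/\varepsilon$. The four lengths defining the boxes are therefore slowly varying.

Put
$$Q_+=\frac{\sigma_0^2}{R^2}e^\Phi(\mathcal A+\mathcal B)e^{-\Phi},\qquad Q_-=\frac{\sigma_0^2}{\kappa R^2}e^\Phi(\mathcal A-\mathcal B)e^{-\Phi},$$
$$\|u\|_1=\|u\|+\|h\nabla_{\mathsf w}u\|+\|h\nabla_{\mathsf x}u\| .$$
Up to a constant, $\phi=h\Phi$ equals
$$\frac{|w/R|^2/8-F/R^2}{1+\mathsf s}-\tau h\log(1+\mathsf s).$$
Write $\zeta=i\xi-d_Y\phi$ and $\zeta_\pm=\zeta_{\mathsf w}\pm\frac\kappa2\zeta_{\mathsf x}$. Define $\xi_\pm$, $\phi_\pm$ and $\nabla_\pm$ in the same way. With $a_2=a_2(z)$, $a_1=a_1(z')$ and $\mathsf e=(a_2-a_1)/\kappa$, set
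$$p_+=2\zeta_{\mathsf s}-a_2(\zeta_+,\zeta_+)-a_1(\zeta_-,\zeta_-),$$
$$p_-=\zeta_{\mathsf t}-(a_1+a_2)(\zeta_{\mathsf w},\zeta_{\mathsf x})-\mathsf e(\zeta_{\mathsf w},\zeta_{\mathsf w})-\tfrac{\kappa^2}4\mathsf e(\zeta_{\mathsf x},\zeta_{\mathsf x}).$$
Then $Q_\pm$ is obtained from $p_\pm$ by substituting $h\partial_Y-d_Y\phi$ for $\zeta$, up to lower-order terms of size $O(h(\rho+R))\|u\|_1$. Note that $h(\rho+R)\le2/\sqrt\tau$. The functions $d_Y\phi$ and $\mathsf e$ are uniformly bounded on the part of a small box in $\mathcal D$.

We claim that there are $b,\tau_0,C$ such that
$$\sqrt h\,\|u\|_1\le C(\|Q_+u\|+\|Q_-u\|)\tag{10}$$
whenever $\tau\ge\tau_0$ and $u\in C_c^\infty(\mathcal D)$ is supported in a box of size $b$.

Suppose not. Then there is a sequence of parameters, centers and functions with
$$b\to0,\qquad \tau\to\infty,\qquad \|u\|_1=1,\qquad \|Q_\pm u\|=o(\sqrt h).$$
We suppress the index and pass to subsequences freely.

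**Step 2. The elliptic range.** Integration by parts gives
$$\operatorname{Re}\langle Q_+u,u\rangle=\int a_2(h\nabla_+u,h\nabla_+\bar u)+a_1(h\nabla_-u,h\nabla_-\bar u)+\mathcal V|u|^2+o(1),\tag{11}$$
where $\mathcal V=-2\phi_{\mathsf s}-a_2(\phi_+,\phi_+)-a_1(\phi_-,\phi_-)$. On the shrinking boxes,
$$-2\phi_{\mathsf s}=\frac{|w|^2/4-2F+2\tau\sigma}{R^2}+o(1),\qquad |\phi_\pm|\le\frac{|w|/4+2F/\rho}R+o(1),$$
with the numerators evaluated at the variable point. Since $a_j\le1.1\,\mathrm{Id}$,
$$\mathcal V\ge\tfrac1{20}-C_3L^2/R^2-o(1),\tag{12}$$
with $C_3$ absolute. By (4), $L\le C\rho$.

If $R/\rho\to\infty$ at the centers, then $L=o(R)$ on the boxes and $\kappa\to1$. In that case (11) is bounded below by a positive constant, a contradiction.

We may therefore assume $R\le C\rho$. On a box of fixed small size, $d_Y\phi$, $a_j$ and $\mathsf e$ are then bounded in $C^\infty$. For $d_Y\phi$ this follows from (4). For $\mathsf e$, apply Lemma 5 to $\kappa^{-1}(a_2-a_1)(z)$, and note that $(z-z')/\kappa$ is a bounded affine function of $Y$. We may assume that all these coefficients converge in $C^\infty$. Moreover, $\operatorname{Op}_h(p_\pm)u=o(\sqrt h)$ in Weyl quantization.

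**Step 3. The norms $\|u\|$ stay away from zero.** By (11),
$$\|h\nabla_{\mathsf w}u\|^2+\kappa^2\|h\nabla_{\mathsf x}u\|^2\le C\|u\|^2+o(1).$$
This suffices unless $\kappa\to0$. In that case we use the commutator inequality
$$\|\operatorname{Op}_h(p_-)u\|^2\ge h\langle\operatorname{Op}_h(\{\operatorname{Re}p_-,\operatorname{Im}p_-\})u,u\rangle-O(h^2).$$
The bracket is a polynomial of degree two in $(\xi_{\mathsf w},\xi_{\mathsf x})$ with coefficients bounded in $C^\infty$. On the shrinking boxes, $\phi_{\mathsf{ww}}=\frac14\mathrm{Id}+o(1)$ and $\partial_{\mathsf w}a_j=o(1)$. So the part of the bracket that is quadratic in $\xi_{\mathsf x}$ equals
$$\tfrac14|(a_1+a_2)\xi_{\mathsf x}|^2+o(1)|\xi_{\mathsf x}|^2 .$$
One integration by parts gives
$$\|h\nabla_{\mathsf x}u\|^2\le C\|h\nabla_{\mathsf w}u\|^2+C\|u\|^2+o(1).$$
Thus $\|u\|\ge1/C$ in both cases.

**Step 4. The contradiction.** Let $\mathfrak m$ be a semiclassical defect measure of the sequence [Zw, Chapter 5]. No mass escapes to large spatial frequencies, since $\|u\|_1=1$. None escapes to large time frequencies either. Indeed, the two equations bound $h\partial_{\mathsf s}u$ and $h\partial_{\mathsf t}u$ in the spatial semiclassical $H^{-1}$ norm. Hence $\mathfrak m\ne0$.

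The support of $\mathfrak m$ lies over $Y=0$, in the zero set of $\lim p_+$. Choose $(0,\xi)$ in this support. There,
$$\operatorname{Re}p_+=a_2(\xi_+,\xi_+)+a_1(\xi_-,\xi_-)+\mathcal V\longrightarrow0 .$$
By (12), $R(1+|\xi_+|+|\xi_-|)$ is at most an absolute constant times $L$. The corresponding original covector has spatial components $R\xi_+/\sigma_0$ and $-R\xi_-/\sigma_0$. With (7), this verifies the hypothesis of Lemma 6 for an absolute $C_1$.

With the multipliers of that lemma, put
$$\tilde p=\frac{\lambda_1+\lambda_2}2\,p_-+\frac{\lambda_1-\lambda_2}{2\kappa}\,p_+=\frac{\sigma_0^2}{\kappa R^2}\,p .$$
Both coefficients are bounded, since $L/\rho\le CR/\rho\le C\kappa$. We may assume that they converge. In the variables $(Y,\xi)$, Lemma 6 reads
$$\frac1{2i}\{\bar{\tilde p},\tilde p\}(0,\xi)\ge\frac{L^4}{400\,\kappa^2\rho^2R^2}\ge\frac{L^4}{400R^4}\ge\frac1{400\,C_1^4}.$$
Choose a real phase-space cutoff $\chi$ with $\chi(0,\xi)=1$, compactly supported where the limiting bracket is positive. Put $u'=\operatorname{Op}_h(\chi)u$ and $Q=\operatorname{Op}_h(\tilde p)$, with the coefficients cut off outside the fixed box. Then $Qu'=o(\sqrt h)$. On the other hand,
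$$h^{-1}\|Qu'\|^2\ge h^{-1}\langle[Q^*,Q]u',u'\rangle\longrightarrow\int\chi^2\lim\frac1i\{\bar{\tilde p},\tilde p\}\,d\mathfrak m>0 .$$
This contradiction proves (10).

**Step 5. Summation.** By slow variation, $\mathcal D$ has a partition of unity $(\chi_k)$ subordinate to boxes of size $b$, with bounded overlap and uniformly bounded rescaled derivatives [Hö, §1.4]. The commutator $[Q_\pm,\chi_k]u$ is $O(h)$ times the norm $\|u\|_1$ on the box.

Apply (10) to $\chi_ke^\Phi v$ and multiply by $\kappa R^2/\sigma_0^2$. Square and sum, using the original measure. The commutator terms are absorbed for large $\tau_0$, because $h\le1/\tau_0$. The weight multiplying $e^\Phi v$ on the left is comparable to
$$\frac{\sqrt h\,\kappa R^2}{\sigma^2}=\frac{R^2}{(\rho+R)\sigma^{3/2}}\ge\frac1{2\sqrt\sigma}.$$
This proves (3). $\square$

## 4. Interior data and the transfer kernel

In §§4–5 we make the following assumption.

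**(Int)** The interiors of $M_1$ and $M_2$ share a nonempty open set $W$. On $I\times W$ we have $P_1=P_2$, and $u_1^f=u_2^f$ for every $f\in L^2(I\times W)$.

We treat two cases together.

- **Case A.** All coefficients are smooth.
- **Case B.** The manifolds coincide, and the operators differ only in their bounded potentials.

Fix a ball $W_0\Subset W$. A *source* is an element $f\in L^2(I\times W_0)$. Using a fixed density on $W_0$, let $v_j^f$ solve $P_j^*v_j^f=f$ with zero final and boundary values.

Fix a smooth source $f_0\ge0$ that is flat at $t=0$ and nonzero on every slice $t>0$. Put
$$\omega_j=u_j^{f_0},\qquad \hat u_j^f=u_j^f/\omega_j .$$
Then $\omega_j>0$ in $I\times M_j^\circ$. Away from the sources,
$$\omega_j(\partial_t-\Delta_{g_j}+X_j)\hat u_j^f=2\langle\nabla\omega_j,\nabla\hat u_j^f\rangle_{g_j}.\tag{13}$$

**Lemma 7.** In Case A, fix $t_0\in I$ and finitely many distinct interior points. The spatial 2-jets of $u_j^f(t_0)$ at these points take all possible values as $f$ ranges over $C_c^\infty(I\times W_0)$.

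*Proof.* Let $\mu$ be a combination of derivatives of point masses that annihilates all these solutions. Define a distribution on $I\times M_j^\circ$ by $\langle v,f\rangle=\langle\mu,u_j^f(t_0)\rangle$. Then $P_j^*v=\delta_{t_0}\otimes\mu$, and $v=0$ on $I\times W_0$.

By hypoellipticity and (UC), $v$ is supported in $\{t=t_0\}$. Locally, then, $v=\sum_{k\le l}\delta_{t_0}^{(k)}\otimes v_k$. The coefficient of $\delta_{t_0}^{(l+1)}$ in the equation gives $v_l=0$. Hence $v=0$ and $\mu=0$. $\square$

A *match* consists of an open set $O\subset I\times M_1^\circ$, a time-preserving diffeomorphism $\Psi$ of $O$ onto an open subset of $I\times M_2^\circ$, and a smooth $c>0$ on $O$. With $Ju=c\,u\circ\Psi$, we require
$$P_1J=JP_2,\qquad Ju_2^f=u_1^f,\qquad J^*v_1^f=v_2^f\qquad\text{for all sources }f .$$
In Case B we also require $J=\mathrm{Id}$.

By (Int) and transposition, the identity on $I\times W$ is a match. In Case A, Lemma 7 shows that any two matches agree on their overlap and that their union is injective. In Case B this is trivial. So there is a largest match. Call its domain $\Omega$.

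**Lemma 8.** There is a kernel $K(z,z')$, defined for $z\in I\times M_2^\circ$, $z'\in I\times M_1^\circ$ and $\sigma>0$, with these properties.

1. $P_2K=0$ in $z$, and $P_1^*K=0$ in $z'$.
2. $|K|+|\nabla_xK|+|\nabla_yK|\le e^{C/\sigma}$ for $z,z'$ in fixed compact sets.
3. Applying $J$ in the first variable gives $JK=G_1$ wherever $JK$ is defined.
4. Applying $J^*$ in the second variable gives $J^*K=G_2$ wherever $J^*K$ is defined.

*Proof.* For $t\in I$, define $\mathcal T(t)u_1^f(t)=u_2^f(t)$. To see that this is well defined, suppose $u_1^f(t)=0$, and replace $f$ by zero after time $t$. Then $u_1^f$ vanishes after time $t$. By (Int), $u_2^f=0$ on $(t,T)\times W$. By (UC) and continuity, $u_2^f(t)=0$.

By (NC), the operator $K(t,s)=\mathcal T(t)U_1(t,s)$ is defined on all of $L^2(M_1)$ and has norm at most $e^{C/\sigma}$. For $s<s'<t'<t$, the definition gives
$$K(t,s)=U_2(t,t')K(t',s')U_1(s',s).$$
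Its kernel is therefore
$$K(z,z')=\big\langle G_2(z;t',\cdot),\,K(t',s')G_1(s',\cdot;z')\big\rangle .$$
This proves property 1. Taking $s',t'$ to trisect $[s,t]$ and using interior estimates proves property 2. Property 3 follows from $Ju_2^f=u_1^f$.

Now let $z\in I\times W_0$. Property 3 gives $K(z,\cdot)=G_1(z,\cdot)$. The identity $J^*v_1^f=v_2^f$ gives $J^*G_1(z,\cdot)=G_2(z,\cdot)$. Thus $J^*K-G_2$ vanishes for $x\in W_0$, and it solves the $P_2$-equation for $t>s$. Property 4 follows from (UC). $\square$

## 5. The match extends everywhere

**Theorem 9.** Under (Int), $\Omega=I\times M_1^\circ$.

We suppose otherwise and derive a contradiction.

### 5.1 A contact point and common coordinates

Some time slice of $\Omega$, say at $t_0$, has a boundary point in $M_1^\circ$. In a chart there, choose $x_0$ in that slice at a small distance $b$ from the boundary point. Choose $\eta>0$ with $[t_0-\eta,t_0+\eta]\times\{x_0\}\subset\Omega$.

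Minimize $|x-x_0|^2+b^2(t-t_0)^2/\eta^2$ over the complement of $\Omega$. A minimizer $z_1$ has $|t-t_0|\le\eta$, and hence $x\ne x_0$. Subtracting the minimum gives a smooth function $\psi_0$ with
$$\psi_0(z_1)=0,\qquad \nabla\psi_0(z_1)\ne0,\qquad \{\psi_0<0\}\subset\Omega,\qquad z_1\notin\Omega .$$
We will extend the match to a neighborhood of $z_1$.

In Case B, use the same chart at $z_1$ for both operators.

In Case A, use Lemma 7 to choose smooth sources $f_1,\dots,f_n$ such that the functions $\hat u_1^{f_i}$ vanish at $z_1$ and have independent gradients there. On $\Omega$ we have $\hat u_1^f=\hat u_2^f\circ\Psi$, and each $\Psi_t$ is a local isometry. Let $z_2\in I\times M_2$ be any limit point of $\Psi(z)$ as $z\to z_1$ in $\Omega$.

By Hopf's lemma, the functions $\hat u_2^{f_i}$ are smooth up to $\partial M_2$. The Gram matrix of their gradients at $z_2$ equals the corresponding matrix at $z_1$, so it is invertible. By (13), their normal derivatives vanish on $\partial M_2$. Hence $z_2$ is an interior point. Lemma 7 then shows that $z_2$ is the only limit point. It lies outside $I\times W$, since $\Psi$ is injective and is the identity there.

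Use the functions $\hat u_j^{f_i}$ as spatial coordinates at $z_j$, and replace $P_j$ by $\omega_j^{-1}P_j\omega_j$. Transform solutions and kernels accordingly. The new operators annihilate $1,x_1,\dots,x_n$, so
$$P_j=\partial_t-a_j(\nabla,\nabla).$$

In both cases the contact point is now $0$, and $J=\mathrm{Id}$ on the nearby part of $\Omega$. The charts avoid the sources. After a linear change of coordinates and a rescaling of $\psi_0$, we have $a_j(0)=\mathrm{Id}$ and $\nabla\psi_0(0)=e_n$. By Lemma 8,
$$K=G_1\ \text{ if }z\in\Omega,\qquad K=G_2\ \text{ if }z'\in\Omega .\tag{14}$$

We apply §3 with $\mathcal A=P_2$ and $\mathcal B=P_1^*$. Fix $r$ so small that (G) holds and $\partial_n\psi>0$ on $B_{2r}$, and that
$$\psi\ge\psi_0/2+|z|^2\ge|z|^2\quad\text{on }B_{2r}\setminus\Omega .\tag{15}$$
Let $e^{C_*/\sigma}$ be the bound from Lemma 8 on $\mathcal D$. Take $\varepsilon=r^2/(8\sqrt{C_*+2})$. By (2),
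$$m-m_0\ge r^2/8\quad\Longrightarrow\quad\Theta\le-C_*-1 .\tag{16}$$
These choices fix $\tau_0$. Constants below are independent of $m_0$ and $\delta$.

### 5.2 Improving the bound on the kernel

**Lemma 10.** If $0\le m_0\le r^2/8$ and $\mathrm H(m_0,\delta)$ holds, then
$$\int_{\mathcal D\cap(B_{r/2}\times B_{r/2})}\sigma^{-2\tau_0-1}e^{2\Theta/\sigma}|K|^2\le C\delta^{-2\tau_0-n/2}.\tag{17}$$

*Proof.* Let $\chi\in C_c^\infty(B_r)$ equal one on $B_{r/2}$. Put $v=\chi(z)\chi(z')K$ and $\mathfrak f=|\mathcal Av|+|\mathcal Bv|$. For $m'\in[-m_*,m_0]$, let $\Theta_{m'}$ be defined with $m'$ in place of $m_0$. The hypothesis $\mathrm H(m',\delta)$ also holds.

Where $\mathfrak f\ne0$, one of $z,z'$ lies outside $B_{r/2}$. If either point is in $\Omega$, use (14), (G) and $F\ge\delta$. Otherwise $m\ge r^2/4$ by (15), and (16) applies. In both cases,
$$e^{2\Theta_{m'}/\sigma}\mathfrak f^2\le C\sigma^{-n-1}e^{-|w|^2/(12\sigma)-2\delta/\sigma}.\tag{18}$$

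Call $m'$ *good* if $\sigma^{-k}e^{\Theta_{m'}/\sigma}v\in L^2$ for every $k$. By (16), $-m_*$ is good.

If $m'$ is good, a cutoff at $\sigma=0$ and mollification show that (3) applies to $v$ for every $\tau\ge\tau_0$. Take $2\tau=2\tau_0+k$, multiply by $\delta^k/k!$, and sum over $k\ge0$. By (18),
$$\int\sigma^{-2\tau_0-1}e^{(2\Theta_{m'}+\delta)/\sigma}|v|^2\le C\int\sigma^{-2\tau_0}e^{(2\Theta_{m'}+\delta)/\sigma}\mathfrak f^2<\infty .$$
So $m''$ is good whenever $\Theta_{m''}\le\Theta_{m'}+\delta/4$. The function $F$ is uniformly continuous on bounded intervals, so finitely many such steps show that $m_0$ is good.

Now (3) with $\tau=\tau_0$, together with (18), bounds the left side of (17) by
$$C\int_0^\infty\sigma^{-2\tau_0-1-n/2}e^{-2\delta/\sigma}\,d\sigma=C\delta^{-2\tau_0-n/2}.\qquad\square$$

### 5.3 A local transfer formula

Keep the hypotheses of Lemma 10. Let $\gamma>0$ be small, depending only on $\tau_0$ and $n$, and let $\delta$ be small. Put
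$$\ell=\delta^{1/2-4\gamma},\qquad O=B_{r/3}\cap\{2\psi<m_0-2\delta^\gamma\}.$$
Choose $\vartheta\in C_c^\infty(\{|\sigma|<2,\ |w|<5\})$ equal to one on $\{|\sigma|\le1,\ |w|\le4\}$. Define
$$\vartheta_z(z')=\vartheta(\sigma/\ell^2,w/\ell),\qquad \Sigma_z=\operatorname{supp}d\vartheta_z\cap\{\sigma>0\},\qquad \mathcal K(z)=\int_{\Sigma_z}|K(z,z')|\,dz' .$$

**Lemma 11.** We have $\|\mathcal K\|_{L^2(O)}\le C\delta^{9/10}$. For every source $f$ and almost every $z\in O$,
$$u_2^f(z)=\int_{\Sigma_z}K(z,z')\,P_1(\vartheta_zu_1^f)(z')\,dz' .\tag{19}$$

*Proof.* Let $z\in O$ and $|z-z'|<10\ell$. Since $\ell\ll\delta^\gamma$, we have $m\le m_0-\delta^\gamma$. By (2), $F\le\ell^2$.

On $\Sigma_z$, either $\sigma\ge\ell^2$ or $|w|\ge4\ell$. Hence $\Theta\ge-\sigma$ there, and also $\sigma\le2\ell^2$. Cauchy–Schwarz and (17) give
$$\|\mathcal K\|_{L^2(O)}^2\le C\ell^{n+2}\,\ell^{4\tau_0+2}\,\delta^{-2\tau_0-n/2}=C\delta^{2-4\gamma(4\tau_0+n+4)}\le C\delta^{9/5}.$$

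Where $|w|>3\ell$, we have $\Theta\ge0$, so $K/\sigma\in L^2$ by (17). Extend $K$ by zero to $\sigma\le0$. A cutoff in $\sigma$ shows that the extension solves both equations, in the sense of distributions, on
$$\{z\in O,\ |z-z'|<10\ell\}\setminus\{\sigma=0,\ |w|\le3\ell\}.$$

Let $\tilde u(z)$ be the right side of (19). For $z$ near a fixed $z_0\in O$, the function $\vartheta_z-\vartheta_{z_0}$ vanishes near the removed set. Since $P_1^*K=0$, we may replace $\vartheta_z$ by $\vartheta_{z_0}$ in the definition of $\tilde u$. The equation $P_2K=0$ then gives $P_2\tilde u=0$ in $O$.

On $O\cap\Omega$, (14) gives $\tilde u=u_1^f=u_2^f$. From any other point of $O$, move in the direction $-e_n$. The function $\psi$ decreases, and (15) keeps us in $B_{r/4}$ until we enter $\Omega$. So the point is joined to $\Omega$ within its time slice of $O$. By (UC), $\tilde u=u_2^f$ on $O$. $\square$

### 5.4 Conclusion in Case A

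Let $f$ be a smooth source. The functions $1,x_1,\dots,x_n$ arise from the same sources for both operators. Subtracting their formulas (19) gives
$$u_2^f(z)-u_1^f(z)=\int_{\Sigma_z}K\,P_1(\vartheta_zu_z)\,dz',$$
where
$$u_z(z')=u_1^f(z')-u_1^f(z)-\nabla u_1^f(z)\cdot(y-x).$$
On the support of $\vartheta_z$ we have $P_1u_z=0$, $u_z=O(\ell^2)$ and $\nabla u_z=O(\ell)$. Hence $P_1(\vartheta_zu_z)=O(1)$, and
$$\|u_1^f-u_2^f\|_{L^2(O)}\le C_f\delta^{9/10}.$$

Let $z\in B_{2r}\setminus\Omega$ satisfy $2\psi(z)<m_0-3\delta^\gamma$. By (15), a ball of radius $\delta^\gamma/C$ about $z$ lies in $O$. Interpolate on this ball against a fixed high-order norm of $u_1^f-u_2^f$. For small $\gamma$,
$$\sum_{|\alpha|\le2}|\partial^\alpha(u_1^f-u_2^f)(z)|\le C_f\,\delta^{-C(n)\gamma}\,\delta^{17/20}\le C_f\,\delta^{4/5}.$$

By Lemma 7 and compactness, there are finitely many smooth sources whose Hessians $\nabla^2u_1^f$ span the symmetric matrices at every point of $\overline{B_r}$. For these we use the identity
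$$(a_1-a_2):\nabla^2u_1^f=P_2(u_1^f-u_2^f).$$
It gives $|(a_1-a_2)(z)|\le C\delta^{4/5}\le\delta^{3/4}$. On $\Omega$ we already have $a_1=a_2$. Thus, for all small $\delta$ and $0\le m_0\le r^2/8$,
$$\mathrm H(m_0,\delta)\ \Longrightarrow\ \mathrm H(m_0-3\delta^\gamma,\ \delta^{9/8}).\tag{20}$$

The smooth matrix $a_1-a_2$ vanishes on $\{\psi_0\le0\}$. By (15), $|a_1-a_2|\le C_k\psi^k$ outside $\Omega$, for every $k$. Hence $\mathrm H(\delta_0^{\gamma/2},\delta_0)$ holds for small $\delta_0$.

Put $\delta_{k+1}=\delta_k^{9/8}$, and take $\delta_0$ so small that $3\sum_k\delta_k^\gamma\le\frac12\delta_0^{\gamma/2}$. Iterating (20) gives $a_1=a_2$ on $B_{2r}\cap\{2\psi<\frac12\delta_0^{\gamma/2}\}$. Therefore $P_1=P_2$ near $0$.

### 5.5 Conclusion in Case B

Here $a_1=a_2$, so $\mathrm H(r^2/8,\delta)$ holds for every $\delta$. For a source $f$, put
$$u_z=u_1^f-\hat u_1^f(z)\,\omega_1 .$$
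This solution vanishes at $z$. Interior regularity gives $u_z=O(\ell)$ and $\nabla u_z=O(1)$ on the support of $\vartheta_z$. By (19),
$$\|u_2^f-\hat u_1^f\omega_2\|_{L^2(O)}\le C_f\,\ell^{-1}\delta^{9/10}\longrightarrow0\qquad(\delta\to0).$$
So $\hat u_1^f=\hat u_2^f$ on a neighborhood of $0$ that does not depend on $f$.

By (13), the continuous vector field $\mathcal Y=\nabla_g\log(\omega_2/\omega_1)$ annihilates every $u_1^f/\omega_1$ there. By (NC), each function $G_1(t,\cdot;z')$ with $s<t$ equals some $u_1^f(t)$. Hence $\mathcal Y(G_1(\cdot,z')/\omega_1)=0$.

Integrate this identity against $P_1\varphi(z')$, with $\varphi\in C_c^\infty(B_r)$. The bound (G) justifies the integration. We obtain $\mathcal Y(\varphi/\omega_1)=0$ for every $\varphi$, so $\mathcal Y=0$.

Thus $\omega_2/\omega_1$ is constant on time slices near $0$. It equals one on $\Omega$, so $\omega_1=\omega_2$ near $0$. Subtracting their equations gives $q_1=q_2$ there. Again $P_1=P_2$ near $0$.

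### 5.6 End of the proof of Theorem 9

In either case, take a small cylinder about $0$ on which $P_1=P_2$ and whose time slices all meet $\{\psi_0<0\}$. By (UC), $u_1^f=u_2^f$ and $v_1^f=v_2^f$ on this cylinder. This is a match whose domain contains $z_1$, a contradiction. $\square$

**Corollary 12.** In Case A, $\Psi$ extends to a diffeomorphism $I\times M_1\to I\times M_2$, and $c$ extends to a smooth positive function.

*Proof.* The inverse of a match is a match for the reversed pair. Applying Theorem 9 to that pair shows that $\Psi$ maps onto $I\times M_2^\circ$.

Each $\Psi_t$ is therefore an isometry of the interiors. It preserves the distance to the boundary, so it intertwines the inward normal flows $\mathrm{Fl}_j$. Near the boundary and locally in time,
$$\Psi_t=\mathrm{Fl}_2^{-b}\circ\Psi_t\circ\mathrm{Fl}_1^{b}$$
for a small fixed $b>0$. This formula extends $\Psi$ smoothly to the boundary, and the same argument applies to its inverse. Finally, $c=\omega_1/(\omega_2\circ\Psi)$ is smooth and positive up to the boundary, by Hopf's lemma. $\square$

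## 6. Boundary data

### 6.1 Boundary determination

Assume the hypotheses of Theorem 1. A smooth family of diffeomorphisms fixing $\partial M_j$ makes the boundary normal coordinates $(y,x_n)$ independent of time. To construct it, cut off and integrate the time derivative of the normal exponential map.

Let $b$ be the resulting coefficient of $\partial_n$ in $P_j$. Conjugate by a positive function equal to $\exp(\frac12\int_0^{x_n}b)$ near the boundary. Each operator and boundary map then has the form
$$P=\partial_t-\partial_n^2-A(\partial_y,\partial_y)+B\cdot\partial_y+q,\qquad \Lambda f=\beta(-\partial_nu+\beta'f),$$
with $\beta'$ smooth.

**Lemma 13.** On $I\times\Gamma$, the functions $\beta,\beta'$ and the Taylor series of $A,B,q$ in $x_n$ agree for the two operators.

*Proof.* Let $A_k,B_k,q_k$ denote the Taylor coefficients. Take boundary data $fe^{i(\theta t/h^2+\eta\cdot y/h)}$, with $f$ supported in a chart, $\theta\ne0$ real, and $\eta\in\mathbb R^{n-1}$.

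Put $\varsigma=x_n/h$. After conjugation by the exponential, $h^2P$ has an expansion $\sum h^k\mathcal L_k$, with
$$\mathcal L_0=-\partial_\varsigma^2+\lambda^2,\qquad \lambda=(i\theta+A_0(\eta,\eta))^{1/2},\qquad \operatorname{Re}\lambda>0 .$$
Set $U_0=fe^{-\lambda\varsigma}$. For $k\ge1$, solve
$$\mathcal L_0U_k=-\sum_{l=1}^k\mathcal L_lU_{k-l},\qquad U_k|_{\varsigma=0}=0,$$
in the class of polynomials in $\varsigma$ times $e^{-\lambda\varsigma}$. Truncations of $\sum h^kU_k$, cut off in $x_n$, solve the problem up to any power of $h$. By the standard estimates for the Dirichlet problem, they give the asymptotic expansion of $\Lambda$.

The leading term is $h^{-1}\beta\lambda f$. Varying $\theta$ and $\eta$ determines $\beta$ and $A_0$.

Let $k\ge1$, and write $[\,\cdot\,]$ for the difference between the two operators. Suppose that $[A_l]$, $[B_{l-1}]$ and $[q_{l-2}]$ vanish for $l<k$, where negative indices denote zero. Then $\mathcal L_l$ and $U_l$ agree for $l<k$, and
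$$[\mathcal L_k]=\varsigma^k[A_k](\eta,\eta)+i\varsigma^{k-1}[B_{k-1}]\cdot\eta+\varsigma^{k-2}[q_{k-2}].$$
Testing the equation for $[U_k]$ against $e^{-\lambda\varsigma}$ gives
$$-\partial_\varsigma[U_k](0)=f\int_0^\infty[\mathcal L_k]\,e^{-2\lambda\varsigma}\,d\varsigma .$$
Equality of the terms of order $h^{k-1}$ in $\Lambda_1$ and $\Lambda_2$ therefore says
$$\frac{k!\,[A_k](\eta,\eta)}{(2\lambda)^{k+1}}+\frac{i(k-1)!\,[B_{k-1}]\cdot\eta}{(2\lambda)^k}+\frac{(k-2)!\,[q_{k-2}]}{(2\lambda)^{k-1}}=0 .$$
For $k=1$, the last term is replaced by $[\beta']$. For fixed $\eta$, the number $\lambda$ takes infinitely many values as $\theta$ varies. So each numerator vanishes, and the induction continues. $\square$

### 6.2 Proof of Theorems 1 and 2

Choose a small nonzero $\phi\in C_c^\infty(\Gamma)$ with $\phi\ge0$. Enlarge each $M_j$ to $\widetilde M_j$ by moving its boundary to $x_n=-\phi(y)$. The added open region is $W=\{-\phi<x_n<0\}$.

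Extend both operators by the same coefficients on $W$. For Theorem 1, Lemma 13 allows both extensions to be smooth. For Theorem 2, use any fixed collar, extend $g$ and $X$ smoothly, and extend the potentials by zero.

We verify (Int). Let $f\in L^2(I\times W)$, and solve for $u_1^f$ on $\widetilde M_1$. Its trace on $I\times\partial M_1$ lies in $L^2(I;H^{3/2})\cap H^{3/4}(I;L^2)$, vanishes at $t=0$, and is supported over $\operatorname{supp}\phi$. By density and causality, $\Lambda_1=\Lambda_2$ on such data.

The $P_2$-solution on $M_2$ with this trace therefore has the same Cauchy data on $I\times\Gamma$ as $u_1^f$. Gluing it to $u_1^f|_{I\times W}$ gives the solution $u_2^f$ on $\widetilde M_2$. Thus (Int) holds. Theorem 2 now follows from Theorem 9 in Case B.

For Theorem 1, Corollary 12 gives $\Psi$ and $c$ on the enlarged manifolds. They equal $\mathrm{id}$ and $1$ on $I\times\overline W$. Restrict them to the original manifolds and undo the normalization of §6.1. This gives the required intertwining identity, with $\Psi=\mathrm{id}$ and $c=1$ on $I\times\{\phi>0\}$.

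Suppose $\phi$ is replaced by a function that is positive on a larger subset of $\Gamma$. Both resulting pairs $(\Psi,c)$ preserve Dirichlet data supported over $\operatorname{supp}\phi$. So both carry $u_2^f$ to $u_1^f$ for all the original sources. By Lemma 7, the two pairs coincide. Hence $\Psi=\mathrm{id}$ and $c=1$ on all of $I\times\Gamma$.

Finally, $\beta_1=\beta_2$ and each $\Psi_t$ is an isometry. Hence $\Lambda_1f-\Lambda_2f=\beta(\partial_\nu c)f$, and $\partial_\nu c=0$ on $I\times\Gamma$. $\square$

### 6.3 Proof of Corollary 3

Apply Theorem 1 with
$$P_j=\partial_t-\mathsf m_j^{-1}\nabla\cdot\mathsf k_j\nabla,\qquad g_j=(\mathsf m_j/\mathsf k_j)\,dx^2,\qquad \beta_j=\sqrt{\mathsf m_j\mathsf k_j}.$$
Each $\Psi_t$ is conformal, fixes $\Gamma$ and preserves its inner side. Its differential on $\Gamma$ is therefore the identity.

If $n=2$, the map $\Psi_t$ is holomorphic and fixes an arc, so it is the identity. If $n\ge3$, it is a Möbius map by Liouville's theorem. A Möbius map fixing a piece of hypersurface is the identity or a reflection in a sphere or plane. The condition on the differential excludes reflections. Thus $\Psi=\mathrm{id}$.

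Next, $P_1c=cP_21=0$, and $c-1$ has zero Cauchy data on $I\times\Gamma$. Extending $c-1$ by zero across $\Gamma$ and applying (UC) gives $c=1$. Hence $P_1=P_2$.

Comparing coefficients shows that $\mathsf k_1/\mathsf k_2=\mathsf m_1/\mathsf m_2$ depends only on $t$. This ratio equals one because $\beta_1=\beta_2$. $\square$
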